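\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\af}{\mathfrak a}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Ib}{\mathbf{I}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Vb}{\mathbf{V}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\rb}{\mathbf{r}}
\DeclareMathOperator{\FI}{FI}
\DeclareMathOperator{\OI}{OI}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Fi}[1]{\mathbf{F}^{\FI, #1}}
\newcommand{\Fo}[1]{\mathbf{F}^{\OI, #1}}
\newcommand{\XI}[1]{\mathbf{X}^{\FI, #1}}
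\let\phi=\varphi
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{$\FI$- and $\OI$-modules over algebras of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We say that an $\FI$-algebra has finite rank if it is generated by finitely many tensors whose flattenings have bounded rank away from the diagonals. This class contains the noetherian polynomial $\FI$-algebras of Nagel and R\"omer, together with all their finitely generated subalgebras. If the base ring is a noetherian $\Q$-algebra, we prove that finitely generated $\FI$- and $\OI$-modules over an algebra of finite rank are noetherian. Over such base rings this establishes a conjecture of Draisma, Eggermont, Farooq and Meier on kernels of equivariant maps. In particular, for every $k$ the ideals of the Gaussian $k$-factor model are finitely generated up to symmetry, which answers a question of Drton, Sturmfels and Sullivant. Over every other noetherian base ring both the noetherianity statement and the conjecture are shown to fail.
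\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a commutative noetherian ring. An $\FI$-algebra over $K$ assigns a $K$-algebra $\Ab_S$ to each finite set $S$, functorially with respect to injections. The basic example is $\Pb$, where $\Pb_S = K[x_{a,i} : 1 \le a \le c,\ i \in S]$ for some fixed $c$. Its ideals are finitely generated by work that goes back to Cohen (see \cite{AH, C, HS}). The main theorem of Nagel and R\"omer \cite[Theorem 6.15]{NR} says that all finitely generated $\FI$-modules over $\Pb$ are noetherian, as are their ordered counterparts, the $\OI$-modules. It matters here that $\Pb$ is generated in \emph{width} one, that is, each variable involves only one element of $S$. The polynomial algebra with variables $x_{i,j}$, where $i \neq j$ both run through $S$, is not noetherian.

Many algebras of interest lie between these two cases. They are generated in larger width, but they embed into $\Pb$ because they are coordinate rings of parametrized varieties. For example, the Gaussian $k$-factor model consists of the matrices $LL^t + D$, where $L$ has $k$ columns and $D$ is positive diagonal. Drton, Sturmfels and Sullivant \cite{DSS} asked whether its ideals are finitely generated up to symmetry. Brouwer and Draisma \cite{BD} confirmed this for $k = 2$, and Draisma \cite{D} proved a set-theoretic version for all $k$. Subalgebras of $\Pb$ are known to be noetherian if they are generated by finitely many monomials \cite{DEKL}, or if they are suitable rings of invariants in characteristic zero (see \cite{CK, D}). Modules over certain monomial subalgebras are treated in \cite[Section 6]{NR}. For arbitrary finitely generated subalgebras, the strongest result we know of is due to Draisma, Eggermont, Farooq and Meier \cite{DEFM}. It gives the ascending chain condition for \emph{radical} ideals and finitely many defining equations \emph{up to radical}. These authors conjecture that the kernel of any homomorphism from a finitely generated $\FI$-algebra to one that is finitely generated in width at most one is finitely generated.

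In this paper we remove the radicals, and we pass from ideals to modules.

An element of $\Ab_{\{1,\ldots,d\}}$ and its translates form a tensor of order $d$ whose diagonal entries are missing. We say that $\Ab$ has \emph{finite rank} if it has finitely many generators such that all sufficiently large minors of the flattenings of the corresponding tensors vanish (see Definition~\ref{def:finite-rank}). Every finitely generated subalgebra of a quotient of $\Pb$ has finite rank. Our main result, Theorem~\ref{thm:main}, states: \emph{If $K$ is a noetherian $\Q$-algebra, then every finitely generated $\FI$- or $\OI$-module over an $\FI$-algebra of finite rank is noetherian.}

It follows that the conjecture of \cite{DEFM} is true over these base rings (see Theorem~\ref{thm:kernel}), and that the question of \cite{DSS} has a positive answer for every $k$ (see Corollary~\ref{cor:factor}). We also obtain uniform degree bounds for the higher syzygies over the ambient, non-noetherian polynomial algebra (see Theorem~\ref{thm:syzygies}).

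Unlike the theorem of Nagel and R\"omer, our result needs an assumption on the noetherian ring $K$, and this assumption cannot be weakened. If some prime number is not a unit in $K$, then $\Pb$ has non-noetherian finitely generated subalgebras for suitable $c$, and the conjecture of \cite{DEFM} is false over $K$ (see Theorem~\ref{thm:sharp}). The first of these two phenomena was already known in characteristic two; see Remark~\ref{rem:history}.

The proof is by induction on width and rank, and \cite[Theorem 6.15]{NR} is the base case. Once the missing diagonal entries of a tensor are filled in, invariant theory replaces it by tensors of smaller order. This use of Reynolds operators is due to Krasilnikov and Draisma (see \cite{CK, D}). Off-diagonal minors, and the completion of tensors with entries in a field, appear in \cite{D, DEFM}. The main difficulty is to return from the larger ring to the original one, because the extension is not finite. Like Nagpal, Sam and Snowden \cite{NSS}, who work with general linear groups, we use finiteness of $\Tor$ to combine information about a torsion part and a torsion-free part. The new ingredients are a completion theorem over rings that may have nilpotents and a comparison of different completions. Leaving one index out of the completion bounds the degree of the minimal relations in that index. Symmetry and the vanishing of the minors then bound their total degree.

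Section~\ref{sec:rank} introduces algebras of finite rank. In Section~\ref{sec:weighted} we set up the multigraded modules that are used in the induction. Section~\ref{sec:completion} contains the results on tensors, and the main theorem is proved in Section~\ref{sec:noeth}. Equations and syzygies are the topic of Section~\ref{sec:syzygies}. We close with the counterexamples in Section~\ref{sec:examples}.


\section{$\FI$-algebras of Finite Rank}
\label{sec:rank}

We begin by fixing terminology, which is mostly that of \cite{NR}. Rings are commutative with unity, $K$ is always noetherian, and $[n] = \{1,\ldots,n\}$. We write $\N$ for the positive and $\N_0$ for the non-negative integers. For a set $X$, let $X^{(d)} \subseteq X^d$ be the set of tuples with pairwise distinct entries. We identify them with the injections $[d] \to X$.

An \emph{$\FI$-algebra} $\Ab$ is a functor from finite sets and injections to $K$-algebras. We do not insist on $\Ab_\emptyset = K$. Put $\Ab_n = \Ab_{[n]}$ and $\eps^* = \Ab(\eps)$. The algebra is \emph{generated in width at most one} if it is generated by $\Ab_0$ and $\Ab_1$. An \emph{$\FI$-module} $\M$ over $\Ab$ is a functor such that each $\M_S$ is an $\Ab_S$-module and $\M(\eps)(aq) = \eps^*(a) \M(\eps)(q)$. Using totally ordered finite sets and increasing injections instead, one obtains \emph{$\OI$-modules} over $\Ab$. A module is \emph{noetherian} if all its submodules are finitely generated, and $\Ab$ is noetherian if it is so as an $\FI$-module over itself.

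The polynomial algebra $\XI{d}$ is given by $\XI{d}_S = K[x_\alpha : \alpha \in S^{(d)}]$. The free modules $\Fi{m}$ and $\Fo{m}$ have components $\bigoplus_\pi \Ab_S e_\pi$, where $\pi$ runs through all injections, respectively all increasing injections, $[m] \to S$. Every finitely generated module is a quotient of a finite direct sum of these. The following result is our starting point.

\begin{thm}[{\cite[Theorem 6.15]{NR}}]
\label{thm:NR}
For each $c \in \N$, all finitely generated $\OI$-modules over $(\XI{1})^{\otimes c}$ are noetherian.
\end{thm}

\begin{defn}
Let $X$ be a set and let $R$ be a ring. A \emph{tensor of order $d$} is a map $y\colon D \to R$, where $D \subseteq X^d$.
\begin{enumerate}
\item For $p \in [d]$, $i \in X$ and $\beta \in X^{d-1}$, let $(i,\beta)_p \in X^d$ arise from $\beta$ by inserting $i$ in position $p$. The \emph{$p$-th flattening} of $y$ is the partially defined matrix with entry $y((i,\beta)_p)$ in row $i$ and column $\beta$. A \emph{minor} is the determinant of a square submatrix all of whose entries are defined.
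\item Let $\rb = (r_1,\ldots,r_d) \in \N_0^d$. We say that $y$ has \emph{rank at most $\rb$} if, for each $p$, all $(r_p+1)$-minors of its $p$-th flattening vanish. We set $|\rb| = r_1 + \cdots + r_d$.
\end{enumerate}
\end{defn}

\begin{defn}
\label{def:finite-rank}
An element $a \in \Ab_d$ of an $\FI$-algebra has \emph{finite rank} if there is some $r$ such that, for every finite set $S$, the tensor $S^{(d)} \to \Ab_S$, $\alpha \mapsto \alpha^*(a)$, has rank at most $(r,\ldots,r)$. The algebra $\Ab$ has \emph{finite rank} if it is generated by finitely many elements of finite rank.
\end{defn}

\begin{rem}
\label{rem:universal}
Let $\Yb = \XI{d_1} \otimes \cdots \otimes \XI{d_s}$. Let $\Ib_r \subseteq \Yb$ be the ideal generated by the $(r+1)$-minors of all flattenings of the $s$ tensors of variables. It is finitely generated because each of these minors involves at most $(r+1) \max_j d_j$ indices. The algebras of finite rank are precisely the quotients of the algebras $\Yb/\Ib_r$.
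\end{rem}

\begin{lem}
\label{lem:products}
\
\begin{enumerate}
\item A tensor of the form $y(\alpha) = \sum_{j=1}^r c_j f_{j,1}(\alpha_1) \cdots f_{j,d}(\alpha_d)$, with $c_j \in R$ and maps $f_{j,p}\colon X \to R$, has rank at most $(r,\ldots,r)$.
\item If $\Ab$ is generated in width at most one, then every element, and hence every finitely generated subalgebra, of $\Ab$ has finite rank.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), every fully defined submatrix of a flattening is the product of a matrix with $r$ columns and a matrix with $r$ rows. For (ii), write $a \in \Ab_d$ as a sum of $r$ products of elements coming from $\Ab_\emptyset, \Ab_{\{1\}},\ldots,\Ab_{\{d\}}$, and apply (i).
\end{proof}


\section{Weighted Algebras and Modules}
\label{sec:weighted}

Our induction requires a multigrading and the freedom to fix finitely many indices. This section provides a setting that has both.

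Let $\Omega$ be the set of rational numbers, regarded only as an ordered set. For a finite subset $T \subset \Omega$, let $G_T$ be the group of increasing bijections of $\Omega$ that fix $T$ pointwise. Every increasing bijection between finite subsets of $\Omega$ extends to an element of $G_\emptyset$. Hence $G_T$ has finitely many orbits on each $\Omega^n$.

A \emph{weight} is a map $w\colon \Omega \to \N_0$ with finite support. Its \emph{size} is $|w| = \sum_i w(i)$, and $\delta_i$ is the weight of size one supported at $i$. Note that $g \in G_T$ fixes $w$ if and only if it fixes $\supp w$ pointwise.

\begin{defn}
\
\begin{enumerate}
\item A \emph{$T$-algebra} is a $K$-algebra $B = \bigoplus_w B_w$, graded by weights, with an action of $G_T$ by $K$-algebra automorphisms such that $g B_w = B_{gw}$, and $g$ is the identity on $B_w$ whenever $gw = w$.
\item A \emph{$T$-module} over $B$ is a graded $B$-module with a semilinear $G_T$-action that has the same two properties. Its \emph{$T$-submodules} are the graded $G_T$-stable submodules. Those of $B$ are called \emph{$T$-ideals}. A $T$-module is \emph{finitely generated} if it is generated by finitely many orbits of homogeneous elements.
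\end{enumerate}
\end{defn}

A $T$-module is also a $U$-module for every finite set $U \supseteq T$. The $G_T$-orbit of a non-zero homogeneous element is in bijection with the orbit of its weight. Thus any finite product of such orbits consists of finitely many $G_U$-orbits.

\begin{defn}
Let $M$ be a $T$-module over $B$.
\begin{enumerate}
\item $M$ is \emph{stably noetherian} if, for every finite set $U \supseteq T$, it satisfies the ascending chain condition on $U$-submodules.
\item An element $x \in M_w$ is \emph{tame} if the $(T \cup \supp w)$-module $Bx$ is stably noetherian.
\end{enumerate}
\end{defn}

The chain condition for a set $U$ implies the one for each smaller set. Hence neither notion changes if $T$ is enlarged. Stably noetherian modules are finitely generated, and they are closed under submodules, quotients and extensions. Translates of tame elements under $G_T$ are tame.

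\begin{lem}
\label{lem:tame}
A $T$-module is stably noetherian if and only if it is generated by finitely many orbits of tame elements. In particular, if $B$ is stably noetherian, then so is every finitely generated $T$-module over $B$.
\end{lem}

\begin{proof}
Necessity is clear. For sufficiency, recall that each $G_T$-orbit splits into finitely many $G_U$-orbits. So it is enough to prove the chain condition on $T$-submodules for a module that is generated by the orbit of one tame element $x$, say of weight $w$. For $v = gw$ with $g \in G_T$, put $x_v = gx$. The module is a quotient of the external direct sum $F = \bigoplus_{v \in G_T w} B x_v$.

Order the weights totally by comparing their values at the largest point where they differ. This order is $G_T$-invariant. For a $T$-submodule $N \subseteq F$, let $\lc_v(N) \subseteq Bx_v$ consist of the components in the summand $Bx_v$ of those elements of $N$ whose components in all $Bx_{v'}$ with $v' > v$ vanish. It is a graded submodule, and $g \lc_v(N) = \lc_{gv}(N)$. In particular, $\lc_w(N)$ is a $(T \cup \supp w)$-submodule of $Bx$.

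Assume $N \subseteq N'$ and $\lc_w(N) = \lc_w(N')$. Then $\lc_v(N) = \lc_v(N')$ for all $v$. Only finitely many summands of $F$ are non-zero in any given weight. Thus, cancelling leading components repeatedly shows that every homogeneous element of $N'$ is in $N$. So $F$ inherits the chain condition from $Bx$.

The last claim follows because $Bx$ is a quotient of $B$, up to a shift of weights.
\end{proof}

A \emph{polynomial $T$-algebra} is a $T$-algebra $P$ that is a polynomial ring over $K$ whose variables are homogeneous of non-zero weight and form finitely many $G_T$-orbits. Then each $P_w$ is a finitely generated $K$-module. Let $\mm$ be the ideal generated by the variables, and put
\[
H_q(M) = \Tor^P_q(M, P/\mm).
\]
The \emph{weights of} a graded module are the weights of its non-zero components. We call the module \emph{bounded} if their sizes are bounded.

\begin{lem}
\label{lem:koszul}
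Let $P$ be a polynomial $T$-algebra.
\begin{enumerate}
\item If $M$ is a subquotient of the $T$-module $P$ and $H_0(M)$ is bounded, then $M$ is finitely generated.
\item Let $P \to B$ be a homomorphism of $T$-algebras, and let $M$ be a stably noetherian $T$-module over $B$. Then each $H_q(M)$ is a finitely generated $T$-module over $B/\mm B$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the graded Nakayama lemma, $M$ is generated by components $M_w$ with $|w|$ bounded. These weights form finitely many orbits, and each $M_w$ is a finitely generated $K$-module.

(ii) Let $V$ be the $K$-span of the variables of $P$. The modules $H_q(M)$ are annihilated by $\mm$. They are the homology of the Koszul complex, whose terms $\bigwedge^q V \otimes_K M$ are $T$-modules over $B$. Such a term is generated by finitely many orbits of elements $v_1 \wedge \cdots \wedge v_q \otimes x$, where the $v_j$ are distinct variables and $x \in M$ is homogeneous. The $B$-module generated by one of these elements is isomorphic to $Bx$, up to a shift of weights. So they are tame, and the terms are stably noetherian by Lemma~\ref{lem:tame}. Their subquotients are therefore finitely generated.
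\end{proof}


\section{Completion of Tensors}
\label{sec:completion}

We now study how to fill in the diagonal of a tensor without raising its rank. The groups $G_T$ play no role here. Throughout, we fix an infinite set $X$, an integer $d \ge 2$, and $\rb \in \N^d$.

\begin{defn}
Let $y$ be a tensor with values in $R$ whose domain contains $X^{(d)}$.
\begin{enumerate}
\item A \emph{$p$-pivot} $\lambda = (I,\Lambda)$ consists of a list $I$ of $r_p$ distinct rows and a list $\Lambda$ of $r_p$ distinct columns such that $(i,\beta)_p \in X^{(d)}$ for all $i \in I$ and $\beta \in \Lambda$. We write $h_\lambda$ for the corresponding $r_p$-minor of the $p$-th flattening of $y$.
\item The \emph{support} of a tuple or a pivot is the set of elements of $X$ occurring in it. A pivot \emph{avoids} a set if its support is disjoint from that set. It avoids a tuple or another pivot if it avoids its support.
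\item The tensor $y$ is \emph{nondegenerate} if, for all $p \in [d]$ and all finite $U \subset X$, no non-zero element of $R$ is annihilated by every $h_\lambda$, where $\lambda$ runs through the $p$-pivots avoiding $U$.
\end{enumerate}
\end{defn}

When $p$ is understood, we write $y(i,\beta)$ for the entries and $y(I,\Lambda)$ for the submatrices of the $p$-th flattening. If $\lambda = (I,\Lambda)$ avoids $i$ and $\beta$, and $y(I,\beta)$ is defined, put
\[
g_\lambda(i,\beta) = y(i,\Lambda) \cdot \adj\big(y(I,\Lambda)\big) \cdot y(I,\beta).
\]
This is a linear combination of the $y(a,\beta)$, $a \in I$, whose coefficients do not depend on $\beta$ and are polynomials in the values of $y$ on $X^{(d)}$. It is also a linear combination of the $y(i,\gamma)$, $\gamma \in \Lambda$, whose coefficients do not depend on $i$. If $y(i,\beta)$ is defined as well, then the minor obtained by bordering $\lambda$ with $i$ and $\beta$ equals $h_\lambda y(i,\beta) - g_\lambda(i,\beta)$. So if $y$ has rank at most $\rb$, then
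\begin{equation}
\label{eq:border}
h_\lambda \, y(i,\beta) = g_\lambda(i,\beta).
\end{equation}
We use this equation to define the missing entries. Since the $h_\lambda$ may all be nilpotent, we cannot simply invert them. Instead we use a standard model of the complete ring of quotients (see \cite{L}).

\begin{prop}
\label{prop:completion}
Let $y\colon X^{(d)} \to R$ be a nondegenerate tensor of rank at most $\rb$. Then there is a ring $Z \supseteq R$ such that $y$ extends to a tensor $X^d \to Z$ of rank at most $\rb$.
\end{prop}

\begin{proof}
Let $Q$ be an injective hull of the $R$-module $R$, and let $Z \supseteq R$ be the center of its endomorphism ring. Fix $p$ and a finite set $U$, and let $\lambda, \mu$ run through the $p$-pivots avoiding $U$. Since $Q$ is an essential extension of $R$, no non-zero element of $Q$, and hence of $Z$, is annihilated by all $h_\lambda$. We claim:
\begin{itemize}
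\item[$(*)$] If elements $f_\lambda \in Z$ satisfy $h_\mu f_\lambda = h_\lambda f_\mu$ for all $\lambda, \mu$, then there is a unique $\zeta \in Z$ with $h_\lambda \zeta = f_\lambda$ for all $\lambda$.
\end{itemize}
Indeed, a relation $\sum b_\lambda h_\lambda = 0$ over $R$ gives $h_\mu \sum b_\lambda f_\lambda = 0$ for all $\mu$, and so $\sum b_\lambda f_\lambda = 0$. Thus, for $m \in Q$, the rule $h_\lambda \mapsto f_\lambda(m)$ defines a homomorphism from the ideal generated by the $h_\lambda$ to $Q$. By injectivity there is some $\zeta(m) \in Q$ with $h_\lambda \zeta(m) = f_\lambda(m)$ for all $\lambda$, and it is unique. Uniqueness implies that $\zeta$ is $R$-linear and commutes with all endomorphisms of $Q$. This proves $(*)$.

Let $D_p$ be the set of $\alpha \in X^d$ such that $\alpha_{p+1},\ldots,\alpha_d$ are pairwise distinct. Then $D_0 = X^{(d)}$ and $D_d = X^d$. Suppose $y$ has been extended to a tensor $D_{p-1} \to Z$ of rank at most $\rb$. We extend it to $D_p$, using the $p$-th flattening and $p$-pivots. Observe that if $(i,\beta)_p \in D_p$, then $(a,\beta)_p \in D_{p-1}$ for every $a$ that does not occur in $\beta$.

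Fix $(i,\beta)_p \in D_p$, and let $\lambda$ and $\mu$ avoid $i$ and $\beta$. Then $g_\lambda(i,\beta)$ and $g_\mu(i,\beta)$ are defined. For columns $\gamma$ where it makes sense, consider
\[
f(\gamma) = h_\mu g_\lambda(i,\gamma) - h_\lambda g_\mu(i,\gamma) = \sum_a b_a \, y(a,\gamma).
\]
Here $a$ runs through the rows of $\lambda$ and $\mu$, and the $b_a$ do not depend on $\gamma$. Let $\nu$ be a pivot avoiding $i, \beta, \lambda$ and $\mu$. For each column $\gamma$ of $\nu$ the entry $y(i,\gamma)$ is defined, and so $f(\gamma) = 0$ by \eqref{eq:border}. Applying \eqref{eq:border} to $\nu$ gives $h_\nu y(a,\beta) = \sum_\gamma y(a,\gamma) c_\gamma$, where $\gamma$ runs through the columns of $\nu$ and the $c_\gamma$ do not depend on $a$. Hence
\[
h_\nu f(\beta) = \sum_\gamma f(\gamma) c_\gamma = 0.
\]
As $\nu$ was arbitrary, we get $f(\beta) = 0$. By $(*)$, there is a unique element $y(i,\beta) \in Z$ such that \eqref{eq:border} holds for all $\lambda$ avoiding $i$ and $\beta$. On $D_{p-1}$ it is the old value, by uniqueness.

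It remains to bound the rank. Let $\Delta$ be an $(r_q+1)$-minor of the $q$-th flattening of the extended tensor. Choose any $p$-pivots $\lambda_0,\ldots,\lambda_{r_q}$ that avoid all indices occurring in $\Delta$. Consider the rows of $\Delta$ if $q = p$ and its columns if $q \neq p$, and call them lines. Along each line the index $i$ in position $p$ is constant. By \eqref{eq:border}, multiplying the $j$-th line by $h_{\lambda_j}$ turns it into a linear combination of the lines obtained by replacing this index by a row of $\lambda_j$. All entries of the new lines are indexed by $D_{p-1}$. By multilinearity, $h_{\lambda_0} \cdots h_{\lambda_{r_q}} \Delta$ is a combination of determinants that either have a repeated line or are $(r_q+1)$-minors of the $q$-th flattening on $D_{p-1}$. Thus it is zero. Removing the factors $h_{\lambda_j}$ one at a time gives $\Delta = 0$.
\end{proof}

Next we consider the universal complete tensor. Let $t = (t_\alpha)_{\alpha \in X^d}$ be a tensor of variables. Let $J \subset \Q[t]$ be the ideal generated by the $(r_p+1)$-minors of its $p$-th flattening for all $p \in [d]$. Let $A$ be the polynomial ring over $\Q$ in variables $c_{a_1,\ldots,a_d}$ and $u^p_{i,a_p}$, where $p \in [d]$, $a_p \in [r_p]$ and $i \in X$. Define
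\[
\theta\colon \Q[t] \to A, \quad t_\alpha \mapsto \sum_{a_1,\ldots,a_d} c_{a_1,\ldots,a_d} \, u^1_{\alpha_1,a_1} \cdots u^d_{\alpha_d,a_d}.
\]
The following fact about subspace varieties is known (compare \cite{LW}). It is the only place where characteristic zero enters.

\begin{lem}
\label{lem:split}
The map $\theta$ induces an injection $\Q[t]/J \to A$ that splits as a map of $\Q[t]/J$-modules.
\end{lem}

\begin{proof}
We use two classical results over $\Q$ (see \cite[Sections 7 and 11]{BV}). First, substituting for a generic $m \times n$ matrix the product of generic $m \times r$ and $r \times n$ matrices gives a ring homomorphism whose kernel is the ideal of $(r+1)$-minors and whose image is the ring of $\GL_r$-invariants. Second, this ideal is the sum of the $\GL_m$-isotypic components whose partitions have more than $r$ parts.

Assume for the moment that $X$ is finite. For $0 \le p \le d$, let $t^p$ be a tensor of variables indexed by $[r_1] \times \cdots \times [r_p] \times X^{d-p}$, and put $S_p = \Q[u^1,\ldots,u^p,t^p]$. For $q > p$, let $J_{p,q} \subset S_p$ be generated by the $(r_q+1)$-minors of the $q$-th flattening of $t^p$, and set $J_p = \sum_{q > p} J_{p,q}$. Substitute for the $p$-th flattening of $t^{p-1}$ the product of $u^p$ and the $p$-th flattening of $t^p$. By the first result, this is a surjection $S_{p-1} \to S_p^{\GL_{r_p}}$ with kernel $J_{p-1,p}$. For $q > p$ it commutes with $\GL(\Q^X)$ acting in position $q$. By the second result, it maps $J_{p-1,q}$ onto the invariants in $J_{p,q}$. Since taking invariants is exact, we obtain
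\[
S_{p-1}/J_{p-1} \cong (S_p/J_p)^{\GL_{r_p}}.
\]
Passing to the direct limit over finite subsets gives the same for infinite $X$. The Reynolds operator splits each inclusion $S_{p-1}/J_{p-1} \to S_p/J_p$. The composite of these inclusions is the map induced by $\theta$.
\end{proof}

Call $t_\alpha$ \emph{off-diagonal} if $\alpha \in X^{(d)}$. Let $\nn \subset \Q[t]$ be the ideal generated by the off-diagonal variables. We need three kinds of relations for the other variables.

\begin{lem}
\label{lem:relations}
\
\begin{enumerate}
\item Let $\tau\colon [d] \to [e]$ be surjective, and put $r = r_1 \cdots r_d$. Then the tensor $X^{(e)} \to \Q[t]/J$, $\beta \mapsto t_{\beta \circ \tau}$, has rank at most $(r,\ldots,r)$.
\item Let $\alpha \in X^d$, and let $\lambda_p$ be a $p$-pivot for each $p \in [d]$. If $\alpha, \lambda_1,\ldots,\lambda_d$ have pairwise disjoint supports, then $h_{\lambda_1} \cdots h_{\lambda_d} t_\alpha$ is congruent modulo $J$ to a polynomial in the off-diagonal variables.
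\item Suppose each element of $X$ occurs at most $c$ times among the entries of $\alpha^1,\ldots,\alpha^n \in X^d$. If $n > c\, d\, |\rb|$, then $t_{\alpha^1} \cdots t_{\alpha^n} \in J + \nn$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma~\ref{lem:split} this may be checked in $A$, where Lemma~\ref{lem:products}(i) applies.

(ii) Apply \eqref{eq:border} for $p = 1,\ldots,d$ in turn. The result is a combination of variables $t_{(a_1,\ldots,a_d)}$, where $a_p$ is a row of $\lambda_p$. These variables are off-diagonal, and so are all variables in the coefficients.

(iii) Fix $n$, and suppose there is a counterexample. Choose one for which $\sigma = \sum_j |\supp \alpha^j|$ is maximal. Every $\alpha^j$ has a repeated entry because the monomial is not in $\nn$. Take a maximal subfamily of the $\alpha^j$ with pairwise disjoint supports, say with $m$ members. The union of their supports has at most $dm$ elements and meets the support of every $\alpha^j$. Hence $n \le cdm$, and so $m > |\rb|$. It follows that, for some $p$, there are $r_p+1$ members of the subfamily in each of which the $p$-th entry also occurs in another position.

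The product of the corresponding variables is the diagonal term of an $(r_p+1)$-minor of the $p$-th flattening. The other terms arise by permuting the $p$-th entries of these tuples. This does not change how often an element of $X$ occurs. However, a tuple that receives a new $p$-th entry gains an element of its support and loses none. So, modulo $J$, our monomial is a combination of monomials that satisfy the assumption and have larger $\sigma$. They lie in $J + \nn$ by maximality, a contradiction.
\end{proof}


\section{Noetherian Modules over Algebras of Finite Rank}
\label{sec:noeth}

In this section $K$ is a noetherian $\Q$-algebra. We first prove a weighted version of the main result.

\begin{defn}
Let $B$ be a $T$-algebra.
\begin{enumerate}
\item A \emph{$T$-tensor} of order $d \ge 0$ in $B$ is a $G_T$-equivariant map $y\colon (\Omega \setminus T)^{(d)} \to B$ such that $y(\alpha)$ is homogeneous of weight
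\begin{equation}
\label{eq:weight}
v + m_1 \delta_{\alpha_1} + \cdots + m_d \delta_{\alpha_d},
\end{equation}
for fixed $m_1,\ldots,m_d \in \N$ and a fixed weight $v$ with $\supp v \subseteq T$.
\item Let $d \in \N$ and $\rho \in \N_0$. We say that $B$ has \emph{type $(d,\rho)$} if it is generated as a $K$-algebra by the entries of finitely many $T$-tensors $y_j$ of order at most $d$, where $y_j$ has rank at most $\rb_j$, and the sum of the $|\rb_j|$ over the tensors of order exactly $d$ is at most $\rho$.
\end{enumerate}
\end{defn}

\begin{rem}
\label{rem:type}
\
\begin{enumerate}
\item The type passes to quotients. A tensor whose rank bound has an entry $0$ vanishes and can be omitted. So, for $d \ge 2$, an algebra of type $(d,0)$ has type $(d-1,\rho')$ for some $\rho'$.
\item If $U \supseteq T$ is finite, then a $T$-algebra of type $(d,\rho)$ is a $U$-algebra of the same type. Indeed, replace each generating tensor by its restriction to indices outside $U$ and by the finitely many slices obtained by fixing some of its indices in $U \setminus T$ and letting the others run through $\Omega \setminus U$. The slices are $U$-tensors of smaller order, and their minors are minors of the original tensor.
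\end{enumerate}
\end{rem}

\begin{lem}
\label{lem:base}
Every $T$-algebra of type $(1,\rho)$ is stably noetherian.
\end{lem}

\begin{proof}
By Remark~\ref{rem:type}(ii), it suffices to consider $T$-ideals. Ignoring the grading, the algebra is a $G_T$-equivariant quotient of some ring $K[x_{a,i} : a \in [c],\ i \in \Omega]$. (Map $x_{a,i}$ to zero if $i \in T$, and treat a tensor of order zero as a constant function of $i \notin T$.)

Let $I$ be a $G_T$-stable ideal of this ring, and put $m = |T|$. For an increasing injection $\pi\colon [m] \to S$, choose an increasing injection $\eps\colon S \to \Omega$ with $\im(\eps \circ \pi) = T$. It is unique up to $G_T$, and so the preimage $I_{S,\pi} \subseteq (\XI{1})^{\otimes c}_S$ of $I$ under $x_{a,i} \mapsto x_{a,\eps(i)}$ does not depend on the choice. The modules $\bigoplus_\pi I_{S,\pi} e_\pi$ form an $\OI$-submodule of $\Fo{m}$. Taking $T \subseteq S \subset \Omega$, we see that it determines $I$. The construction preserves inclusions, and so Theorem~\ref{thm:NR} gives the chain condition.
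\end{proof}

For the next three statements we fix $d \ge 2$ and $\rho \ge 1$, and we assume:
\begin{itemize}
\item[(H)] For every noetherian $\Q$-algebra $K$ and every $T$, all $T$-algebras of type $(d,\rho-1)$ are stably noetherian.
\end{itemize}
We consider a $T$-algebra $B$ of type $(d,\rho)$ with a distinguished generating tensor $y$ of order $d$ and rank bound $\rb \in \N^d$. Pivots and the minors $h_\lambda$ refer to $y$ and $\rb$.

\begin{lem}
\label{lem:peel}
Let $x$ be a homogeneous element of a $T$-module over $B$. Suppose there are $p \in [d]$ and a finite set $U$ such that $h_\lambda x$ is tame for every $p$-pivot $\lambda$ avoiding $U$. Then $x$ is tame.
\end{lem}

\begin{proof}
We may enlarge $U$ so that it contains $T$ and the support of the weight of $x$. The minors $h_\lambda$ in question are homogeneous and form finitely many $G_U$-orbits. Let $\af$ be the $U$-ideal they generate. By Lemma~\ref{lem:tame}, $\af x$ is stably noetherian. Modulo $\af$, the restriction of $y$ to $(\Omega \setminus U)^{(d)}$ satisfies the rank bound with $r_p$ lowered by one. So $B/\af$ is a $U$-algebra of type $(d,\rho-1)$. By (H), the module $Bx/\af x$ is stably noetherian, and hence so is $Bx$.
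\end{proof}

Only finitely many of the generators of $B$ have weight zero, and they are fixed by $G_T$. Replacing $K$ by a polynomial ring over $K$ in finitely many variables, we assume there are none. Let $P$ be the polynomial $T$-algebra with one variable for each entry of each generating tensor of $B$. The functors $H_q$ and the ideal $\mm$ refer to $P$. The following result is the core of the argument.

\begin{prop}
\label{prop:key}
If $y$ is nondegenerate, then $H_1(B)$ is bounded.
\end{prop}

\begin{proof}
Let $U \supseteq T$ be any finite set. We apply Section~\ref{sec:completion} with $X = \Omega \setminus U$. For each $\alpha \in X^d \setminus X^{(d)}$, adjoin to $B$ a variable $z_\alpha$, and give both $z_\alpha$ and all $t_\alpha$ the weights prescribed by formula \eqref{eq:weight} for $y$. Map $\Q[t]$ to $B[z]$ by sending $t_\alpha$ to $y(\alpha)$ if $\alpha \in X^{(d)}$ and to $z_\alpha$ otherwise. The generators of $J$ are homogeneous, and so
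\[
C = B[z]/J B[z]
\]
is a $U$-algebra. The restriction of $y$ to $X^{(d)}$ is nondegenerate. Hence $B \to C$ is injective by Proposition~\ref{prop:completion}.

\smallskip
\emph{Step 1. $C$ is stably noetherian.}
Regard $B$ as a $U$-algebra as in Remark~\ref{rem:type}(ii). Let $B' \subseteq B$ be generated by all generating $U$-tensors except the restriction of $y$ to $X^{(d)}$. Then $C$ is a quotient of $B' \otimes_\Q \Q[t]/J$. By Lemma~\ref{lem:split}, this ring is a direct summand of $B' \otimes_\Q A$, and so each of its ideals is the contraction of its extension. Give $c_{a_1,\ldots,a_d}$ the weight $v$ and $u^p_{i,a}$ the weight $m_p \delta_i$. Then the inclusion is a homomorphism of $U$-algebras. The variables of $A$ form tensors of order at most $1 < d$. Thus $B' \otimes_\Q A$ has type $(d,\rho-1)$, and the claim follows from (H).

\smallskip
Let $C_k \subseteq C$ be the image of the polynomials of degree at most $k$ in $z$. Consider the associated graded ring and its ideal
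\[
E = B \oplus E_+, \qquad E_+ = \bigoplus_{k \ge 1} C_k/C_{k-1}.
\]
The $U$-algebra $E$ is a quotient of $B[z]$. If an element of $JB[z]$ has degree at most $k$ in $z$, then its part of degree $k$ vanishes in $E$.

\smallskip
\emph{Step 2. $E_+$ is a stably noetherian $E$-module.}
The $z_\alpha$ are the entries of the $U$-tensors $\beta \mapsto z_{\beta \circ \tau}$, where $\tau\colon [d] \to [e]$ is surjective and $e < d$. Their minors are forms in $z$. So the rank bounds of Lemma~\ref{lem:relations}(i) remain true in $E$. It follows that $E$ has type $(d,\rho)$, with the restriction of $y$ as distinguished tensor. In particular, Lemma~\ref{lem:peel} applies to $E$.

By Lemma~\ref{lem:relations}(ii), we have $h_{\lambda_1} \cdots h_{\lambda_d} z_\alpha = 0$ in $E$ whenever each $\lambda_p$ is a $p$-pivot and all supports are pairwise disjoint. Descending induction on $p$, using Lemma~\ref{lem:peel}, shows that $h_{\lambda_1} \cdots h_{\lambda_p} z_\alpha$ is tame whenever $\alpha, \lambda_1,\ldots,\lambda_p$ have pairwise disjoint supports. For $p = 0$ this says that $z_\alpha$ is tame. The $z_\alpha$ generate $E_+$ and form finitely many orbits, so Lemma~\ref{lem:tame} gives the claim.

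\smallskip
\emph{Step 3. There is a constant $c_U$ such that each weight of $H_1(B)$ is a sum $w' + w''$, where $|w'| \le c_U$ and $w''$ is the weight of a monomial of $\Q[t]$ that is not in $J + \nn$.}
There is an exact sequence
\[
H_2(C/B) \longrightarrow H_1(B) \longrightarrow H_1(C).
\]
The $P$-module $C/B$ is the union of the submodules $C_k/B$, and $\Tor$ commutes with direct limits. Hence each weight of $H_2(C/B)$ is a weight of some $H_2(C_k/C_{k-1})$ with $k \ge 1$. So each weight of $H_1(B)$ is a weight of $H_1(C)$ or of $H_2(E_+)$. By Steps 1 and 2 and Lemma~\ref{lem:koszul}(ii), these are finitely generated $U$-modules over $C/\mm C$ and $E/\mm E$, respectively.

It now suffices to see that both rings are quotients of $K \otimes_\Q \Q[t]/(J + \nn)$. This is clear for $C/\mm C$. If $\Delta$ is one of the $(r_p+1)$-minors generating $J$, then setting its off-diagonal variables equal to zero leaves exactly its part of degree $r_p+1$ in $z$. This part vanishes in $E$, which settles the case of $E/\mm E$.

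\smallskip
\emph{Step 4.} We now vary $U$, observing that $H_1(B)$ does not depend on it. First take $U = T \cup \{i\}$ with $i \notin T$. The weights of the variables $t_\alpha$ then vanish at $i$, because $\supp v \subseteq T$ and $i \notin X$. By Step 3, we get $w(i) \le c_U$ for every weight $w$ of $H_1(B)$. The set of these weights is $G_T$-stable, and $G_T$ has finitely many orbits on $\Omega \setminus T$. So there is one constant $c$ such that
\[
w(i) \le c \quad \text{for all weights $w$ of $H_1(B)$ and all } i \in \Omega \setminus T.
\]
Now take $U = T$, and write $w = w' + w''$ as in Step 3. Since $w''(i) \le c$, each $i \in X$ occurs at most $c$ times in the indices of the corresponding monomial. By Lemma~\ref{lem:relations}(iii), its degree is at most $c\,d\,|\rb|$. Therefore
\[
|w| \le c_T + c\,d\,|\rb| \, (|v| + m_1 + \cdots + m_d). \qedhere
\]
\end{proof}

\begin{cor}
\label{cor:bounded}
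$H_1(B)$ is bounded, whether or not $y$ is nondegenerate.
\end{cor}

\begin{proof}
Let $L$ be the sum of all stably noetherian $T$-ideals of $B$. By Lemma~\ref{lem:tame}, a homogeneous element of $B$ lies in $L$ if and only if it is tame. The annihilator of a set of homogeneous elements is graded. So Lemma~\ref{lem:peel} shows that the image of $y$ in $B/L$ is nondegenerate, and $H_1(B/L)$ is bounded by Proposition~\ref{prop:key}. Consider the exact sequence
\[
H_1(L) \to H_1(B) \to H_1(B/L) \to H_0(L) \to H_0(B).
\]
The last module is concentrated in weight zero. Thus $H_0(L)$ is bounded, and $L$ is finitely generated by Lemma~\ref{lem:koszul}(i). Its generators are tame, so $L$ is stably noetherian. By Lemma~\ref{lem:koszul}(ii), $H_1(L)$ is finitely generated over $B/\mm B$, a quotient of $K$. Hence it is bounded, and so is $H_1(B)$.
\end{proof}

\begin{thm}
\label{thm:weighted}
For all $d$ and $\rho$, every $T$-algebra of type $(d,\rho)$ is stably noetherian.
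\end{thm}

\begin{proof}
We use induction on $(d,\rho)$ in the lexicographic order, for all $K$ and $T$ at once. By Lemma~\ref{lem:base} and Remark~\ref{rem:type}(i), we may assume that $d \ge 2$, that (H) holds, and that the algebra $B$ is as above. By Remark~\ref{rem:type}(ii), it suffices to show that every $T$-ideal $I$ of $B$ is finitely generated. Corollary~\ref{cor:bounded} applies to $B/I$. So the exact sequence $H_1(B/I) \to H_0(I) \to H_0(B)$ shows that $H_0(I)$ is bounded, and Lemma~\ref{lem:koszul}(i) finishes the proof.
\end{proof}

A homogenization now yields our main result. No grading is assumed in it.

\begin{thm}
\label{thm:main}
Let $\Ab$ be an $\FI$-algebra of finite rank over a noetherian $\Q$-algebra $K$.
\begin{enumerate}
\item All finitely generated $\OI$-modules over $\Ab$ are noetherian.
\item All finitely generated $\FI$-modules over $\Ab$ are noetherian.
\end{enumerate}
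\end{thm}

\begin{proof}
(i) We may assume $\Ab = \Yb/\Ib_r$ as in Remark~\ref{rem:universal}, and it is enough to prove the chain condition for each $\Fo{m}$. Let $B$ be the direct limit of the $\Ab_S$ over the finite subsets $S \subset \Omega$. Give a variable with index $\alpha$ the weight $\sum_p \delta_{\alpha_p}$. The minors are homogeneous, so $B$ is an $\emptyset$-algebra and $\Ab_S = \bigoplus_{\supp w \subseteq S} B_w$. Adjoin variables $s_i$ of weight $\delta_i$ for $i \in \Omega$, and put $F = \bigoplus_\pi B[s] e_\pi$. Here $\pi$ runs through the increasing injections $[m] \to \Omega$, and $e_\pi$ has weight $\sum_j \delta_{\pi(j)}$. By Theorem~\ref{thm:weighted} and Lemma~\ref{lem:tame}, $F$ is stably noetherian.

Setting all $s_i$ equal to $1$ gives maps $\eta_w\colon F_w \to \Fo{m}_{\supp w}$. To an $\OI$-submodule $\Nb \subseteq \Fo{m}$ we assign
\[
N = \bigoplus_w \eta_w^{-1}(\Nb_{\supp w}) \subseteq F.
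\]
Functoriality of $\Nb$ for the inclusions $\supp w \subseteq \supp(w + w')$ shows that $N$ is a $B[s]$-submodule. Functoriality for increasing bijections shows that it is $G_\emptyset$-stable. Multiplying its homogeneous parts by suitable monomials in the $s_i$, we can write any element of $\Fo{m}_S$ as $\eta_w(f)$ for some $w$ with $\supp w = S$. Thus $N$ determines $\Nb$. The assignment preserves inclusions, and so $\Fo{m}$ is noetherian.

(ii) Each injection $[m] \to [n]$ is a permutation followed by an increasing injection. Hence a finitely generated $\FI$-module is finitely generated as an $\OI$-module, and (i) applies.
\end{proof}

Together with Lemma~\ref{lem:products}(ii), this gives:

\begin{cor}
\label{cor:subalgebra}
Let $\Bb$ be any finitely generated subalgebra of $(\XI{1})^{\otimes c}$, or of a quotient of it, over a noetherian $\Q$-algebra. Then all finitely generated $\FI$- and $\OI$-modules over $\Bb$ are noetherian.
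\end{cor}

For ideals, this was shown in \cite{DEKL} when $\Bb \subseteq (\XI{1})^{\otimes c}$ is generated by monomials, and in \cite{D} when $K$ is a field and $\Bb$ is generated by the maximal minors. The case of radical ideals is due to \cite{DEFM}. The results of \cite{DEFM, DEKL} hold over every noetherian ring.


\section{Stabilization of Equations and Syzygies}
\label{sec:syzygies}

We continue to assume that $K$ is a noetherian $\Q$-algebra. Since a bound on the rank is expressed by finitely many equations, Theorem~\ref{thm:main} also gives information about algebras that are not noetherian. We begin with the conjecture stated in \cite[Section 1.1]{DEFM}.

\begin{thm}
\label{thm:kernel}
Let $\phi\colon \Bb \to \Ab$ be a homomorphism of $\FI$-algebras over $K$. If $\Bb$ is finitely generated and $\Ab$ is generated in width at most one, then $\ker \phi$ is a finitely generated ideal.
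\end{thm}

\begin{proof}
Choose a surjection $\Yb \to \Bb$ with $\Yb$ as in Remark~\ref{rem:universal}. By Lemma~\ref{lem:products}(ii), there is some $r$ such that the image $\Ib \subseteq \Bb$ of $\Ib_r$ lies in $\ker \phi$. The ideal $\Ib$ is finitely generated, and $\Bb/\Ib$ has finite rank. By Theorem~\ref{thm:main}, $(\ker \phi)/\Ib$ is finitely generated as well.
\end{proof}

Let $I_{k,n}$ be the ideal of real polynomials in the entries $\sigma_{i,j} = \sigma_{j,i}$ of a symmetric $n \times n$ matrix that vanish on the $k$-factor model, that is, on all matrices $LL^t + D$ with $L \in \R^{n \times k}$ and $D$ positive diagonal.

\begin{cor}
\label{cor:factor}
For every $k$ there is an integer $n_0$ such that, for all $n \ge n_0$, the ideal $I_{k,n}$ is generated by the polynomials obtained by evaluating $I_{k,n_0}$ on the principal $n_0 \times n_0$ submatrices.
\end{cor}

\begin{proof}
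The ideals $I_{k,n}$ form the kernel of the homomorphism to $(\XI{1})^{\otimes (k+1)}$ given by
\[
\sigma_{i,j} \mapsto \sum_{a=1}^k x_{a,i} x_{a,j} \quad (i \neq j), \qquad \sigma_{i,i} \mapsto x_{k+1,i} + \sum_{a=1}^k x_{a,i}^2.
\]
By Theorem~\ref{thm:kernel}, this kernel is generated by the $I_{k,m}$ with $m \le n_0$ for some $n_0$. If $m \le n_0 \le n$, then each injection $[m] \to [n]$ factors through an increasing injection $[n_0] \to [n]$.
\end{proof}

For higher syzygies we use the Koszul complex, as Snowden does in \cite{S}.

\begin{thm}
\label{thm:syzygies}
Let $\Yb = \XI{d_1} \otimes \cdots \otimes \XI{d_s}$ have its standard grading. Let $\M$ be a finitely generated graded $\FI$- or $\OI$-module over a graded quotient $\Ab$ of $\Yb$ that has finite rank. Then, for each $q \ge 0$,
\[
S \mapsto \Tor_q^{\Yb_S}(\M_S, K)
\]
is a finitely generated module over the constant algebra $K$. In particular, the degrees occurring in $\Tor_q^{\Yb_n}(\M_n,K)$ are bounded independently of $n$.
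\end{thm}

\begin{proof}
Let $\Vb_S$ be the $K$-span of the variables of $\Yb_S$. The module in question is the homology of the Koszul complex at $\bigwedge^q \Vb \otimes_K \M$. If $\M$ is generated on sets of size at most $m$, then this term is generated over $\Ab$ by finitely many elements on sets of size at most $m + q \max_j d_j$. By Theorem~\ref{thm:main}, the homology is finitely generated over $\Ab$. The variables act on it as zero, so it is finitely generated over $K$. Finally, the maps induced by injections preserve degrees.
\end{proof}

\begin{ex}
Let $X_n$ be the closure of the set of tensors $\big(\sum_{a=1}^k x_{a,i_1} \cdots x_{a,i_d}\big)$, indexed by the $d$-subsets $\{i_1,\ldots,i_d\}$ of $[n]$, over a field of characteristic zero. This is the cone over the $k$-th secant variety of the toric variety of a hypersimplex. Fix $d$, $k$ and $q$. Then the ideals of the $X_n$ are finitely generated up to symmetry, and the degrees of their minimal $q$-th syzygies are bounded independently of $n$. The same holds for the ideals $I_{k,n}$. Our proofs do not provide explicit bounds.
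\end{ex}


\section{Counterexamples}
\label{sec:examples}

We now show that the assumption on the base ring is necessary. Let $K$ be a noetherian ring in which a prime number $\ell$ is not a unit. Write the variables of $\Pb = (\XI{1})^{\otimes 2\ell}$ as $u_{a,i}$ and $v_{a,i}$ with $a \in [\ell]$, and put $s_i = u_{1,i} v_{1,i}$. Let $\Ab$ be the quotient of $\Pb$ by the relations
\[
\ell = 0, \qquad u_{a,i} v_{a,i} = s_i, \qquad u_{a,i} v_{b,i} = 0 \quad (a \neq b).
\]
Define
\[
\phi\colon \XI{2} \to \Pb, \quad x_{i,j} \mapsto \sum_{a=1}^{\ell} u_{a,i} v_{a,j},
\]
and let $\psi\colon \XI{2} \to \Ab$ be the induced map.

\begin{prop}
\label{prop:cycles}
The ideal $\phi(\ker \psi)$ of the algebra $\im \phi$ is not finitely generated. In particular, $\ker \psi$ is not finitely generated.
\end{prop}

\begin{proof}
Grade $\Pb_n$ by recording, for each $i$, the degree in the $u_{a,i}$ and the degree in the $v_{a,i}$. This induces gradings on $\Ab_n$ and $\XI{2}_n$ that are preserved by $\phi$ and $\psi$. For $n \ge 2$, let $W \subset \XI{2}_n$ be the component in which all these degrees are one. It has the basis $x_\sigma = \prod_j x_{j,\sigma(j)}$, where $\sigma$ runs through the permutations of $[n]$ without fixed points. Let $c(\sigma)$ be the number of cycles of $\sigma$. We have
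\[
\phi(x_\sigma) = \sum_{a\colon [n] \to [\ell]} \ \prod_{j=1}^n u_{a(j),j} \, v_{a(\sigma^{-1}(j)),j}.
\]
In $\Ab_n$ only the maps $a$ that are constant on cycles contribute. Hence $\psi(x_\sigma) = \ell^{c(\sigma)} s_1 \cdots s_n = 0$.

Let $\chi\colon W \to K/\ell K$ be the linear map with $\chi(x_\sigma) = 1$ if $c(\sigma) = 1$ and $\chi(x_\sigma) = 0$ otherwise. For $i \in [n]$, let $\psi_i\colon \XI{2}_n \to \Ab_{[n] \setminus \{i\}}$ be $\phi$ followed by the substitution $u_{1,i} = v_{1,i} = 1$ and $u_{a,i} = v_{a,i} = 0$ for $a > 1$. Now the value of $a$ on the cycle through $i$ must be $1$. So $\psi_i(x_\sigma) = \ell^{c(\sigma)-1} \prod_{j \neq i} s_j$, that is,
\[
\psi_i(f) = \chi(f) \prod_{j \neq i} s_j \quad \text{for all } f \in W.
\]
The product on the right is a basis over $K/\ell K$ of its graded component. Thus $\chi$ vanishes on $W \cap \ker \psi_i$ for every $i$.

Suppose $\phi(\ker \psi)$ is finitely generated. Let $n$ be large, and let $\sigma$ be an $n$-cycle. Then $x_\sigma = f_0 + f_1 + \cdots + f_n$, where $\phi(f_0) = 0$ and, for $i \ge 1$, the element $f_i$ is in the ideal generated by $(\ker \psi)_{[n] \setminus \{i\}}$. Taking homogeneous parts, we may assume that all $f_i$ are in $W$. Since $\psi_i$ agrees with $\psi$ on $\XI{2}_{[n] \setminus \{i\}}$, we have $\psi_i(f_i) = 0$, and also $\psi_i(f_0) = 0$. This gives $1 = \chi(x_\sigma) = 0$ in $K/\ell K$, a contradiction.
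\end{proof}

\begin{thm}
\label{thm:sharp}
For a noetherian ring $K$, the following are equivalent:
\begin{enumerate}
\item $K$ is a $\Q$-algebra;
\item finitely generated $\FI$- and $\OI$-modules over $\FI$-algebras of finite rank over $K$ are noetherian;
\item for all $c$, every finitely generated subalgebra of $(\XI{1})^{\otimes c}$ is noetherian;
\item every homomorphism from a finitely generated $\FI$-algebra over $K$ to one that is finitely generated in width at most one has a finitely generated kernel.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorems~\ref{thm:main} and \ref{thm:kernel}, (i) implies (ii) and (iv). By Lemma~\ref{lem:products}, (ii) implies (iii). If (i) fails, then some prime is not a unit in $K$, and Proposition~\ref{prop:cycles} refutes (iii) and (iv).
\end{proof}

\begin{rem}
\label{rem:history}
\
\begin{enumerate}
\item Cycles were used by Draisma, Krasilnikov and Krone, following an idea of Vaughan-Lee, to show that (iii) fails over fields of characteristic two (see the accounts in \cite{CK, G1}). Related non-noetherian algebras in positive characteristic are given in \cite{CK, G2}. The argument above is modeled on the indecomposability of long traces of $\ell \times \ell$ matrices in characteristic $\ell$ (see \cite{DKZ}).
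\item The target of $\psi$ is not a polynomial algebra. We do not know whether (iv) holds in positive characteristic for homomorphisms to $(\XI{1})^{\otimes c}$.
\end{enumerate}
\end{rem}

Finally, the statement about modules in Theorem~\ref{thm:main} does not follow formally from the one about ideals. Such an implication is proposed in \cite[Conjecture 6.20]{NR}. It fails because of a familiar antichain, the paths with marked ends.

\begin{ex}
Let $K$ be a field. Let $\Ab_S$ be the ring of $K$-valued functions on the set of graphs with vertex set $S$ whose components are paths. Passing to induced subgraphs makes $\Ab$ an $\FI$-algebra. Its ideals correspond to the classes of such graphs that are closed upwards in the induced subgraph order. This order is a well-quasi-order, by Higman's lemma \cite{H} applied to the lists of component sizes. Hence $\Ab$ is noetherian.

For $n \ge 2$, let $f_n \in \Ab_n$ be the indicator function of the path $1,2,\ldots,n$, and put $q_n = f_n e_{(1,n)} \in \Fi{2}_n$. Suppose $q_n$ lies in the submodule generated by the $q_m$ with $m < n$. Evaluating the coefficient of $e_{(1,n)}$ at this path, we find in it a shorter path from $1$ to $n$, which is absurd. So $\Fi{2}$ is not noetherian over $\Ab$.
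\end{ex}


\end{document}
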